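\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prg}[thm]{}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\Qq}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Ff}{{\mathbb F}}
\newcommand{\Ob}{{\mathcal O}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\Yc}{{\mathcal Y}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\hh}{\hat h}
\newcommand{\pr}{\operatorname{pr}_\Gamma}
\newcommand{\prgref}[1]{{\bf\ref{#1}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Degree of Contact and Albanese Maps]{Degree of Contact, Albanese Maps and Diophantine Approximations}
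\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}
The Subspace Theorem of W.~M.~Schmidt \cite{Sc} controls systems of diophantine approximations on projective spaces. G.~Faltings and G.~W\"ustholz treated an arbitrary projective variety $X$. They attach to a system a sum of expected values, and show that the solutions are not Zariski dense once this sum exceeds $1$ (\cite{FW}, Theorem 7.3). R.~Ferretti \cite{Fe} recognised the expected values as Mumford's degrees of contact, and looked among Chow-unstable varieties for systems that escape the Subspace Theorem. Later J.-H.~Evertse and Ferretti \cite{EF} deduced the criterion from the Subspace Theorem for every $X$. This leaves a question: is there a criterion for general $X$ which is really stronger, and what geometry does it measure?

We give such a criterion. The missing term comes from the Albanese map $a:X\to A$. A projective embedding of $X$ determines a polarization $\Theta$ of $A$, dual to the $L^2$-norm on holomorphic $1$-forms. Let $\Gamma\subset A(\Qb)$ have finite rank $\rho$, and let $\pr$ be the orthogonal projection onto its span. Theorem \ref{th:main} lowers the threshold of Faltings and W\"ustholz from $1$ to
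$$
1-\frac{\hh_\Theta(\pr a(x))}{h(x)}.
$$
It applies to all algebraic points, whatever their degree. The large solutions lie on at most $c^{1+\rho}$ hypersurfaces of degree at most $c$, where $c$ is uniform in families and independent of the field, the places and $\Gamma$. The criterion of \cite{FW}, the Mordell conjecture and Faltings' approximation theorem on abelian varieties (\cite{Fa1}, with an exceptional closed set) are special cases.

The new term cannot be improved in general. It gives an asymptotic formula for the N\'eron--Tate distance from a point of $\Gamma$ to any subvariety $X$ of an abelian variety $A$ (Theorem \ref{th:dist}). If $A$ has Picard number one, or if $X$ is a curve in its Jacobian, the formula reads
$$
\inf_{x\in X(\Qb)}\hh(x-\gamma)=\Big(\frac{\operatorname{codim}X}{\dim A}+o(1)\Big)\hh(\gamma),\qquad \gamma\in\Gamma,\ \hh(\gamma)\to\infty .
$$
This is a sharp form of the Mordell--Lang theorem for points of large height. Earlier work of B.~Poonen \cite{Po} and G.~R\'emond \cite{Re2} shows that, outside an exceptional set, $X$ avoids a small neighbourhood of $\Gamma$, and then a narrow cone around it. We find the exact width of the cone. For rational points we also obtain a Subspace Theorem whose targets move on an abelian variety (Theorem \ref{th:sub}), and a result on integral points (Theorem \ref{th:int}).

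Proofs of Vojta's conjecture for points of bounded degree have just been announced by L.~Alp\"oge and a collaborator, and by OpenAI (\cite{OA}; see \cite{Le3}). We make no use of them. Our results on rational points, in \S\S4--5, are of the kind that this conjecture predicts, and overlap with those announcements. The main results, Theorems \ref{th:main} and \ref{th:dist}, concern points of unbounded degree, for which the conjecture is false in general \cite{Le2}. Some of their qualitative consequences may well be derivable from it with further work, but they are not cases of it, and we see no way to obtain from it the uniform bound.

The proof joins the method of \cite{FW} to that of P.~Vojta \cite{Vo1} and Faltings \cite{Fa1}. For curves and points of bounded degree such a unification is due to Vojta \cite{Vo2}. The form of our count follows \cite{EF} and \cite{Re1}. Representing a section by a tuple of polynomials goes back to \cite{Bo} and \cite{Fa1}, and A.~Levin \cite{Le3} has recently used this device with the map $\sigma$ of \S2 for blow-ups of abelian surfaces. Two steps are specific to this paper. First, Morse inequalities and the law of large numbers determine when a Vojta bundle on $X^m$ has sections. (A similar combination is used for jet bundles in \cite{De2}.) Second, a semicontinuity argument carries these sections to the subvarieties produced by the Product Theorem, so that no positivity has to be checked on them.

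\section{Preliminaries}

\begin{prg}\label{p:heights}
We fix $\Qb\subset\Cc$. Varieties are integral, and defined over $\Qb$ unless otherwise stated. The absolute values of a number field $K$ are normalized so that the product formula holds and $h(x)=\sum_v\log|x|_v$ is the absolute height, where $|x|_v=\max_j|x_j|_v$. If $w|v$ is a place of $K'\supseteq K$, then $|\cdot|_w=|\cdot|_v^{\nu_w}$ on $K$, with $\sum_{w|v}\nu_w=1$.

Let $f$ be a finite list of polynomials. For finite $v$, let $\|f\|_v$ be the largest absolute value of a coefficient. For infinite $v$, let it be the largest sum of the moduli of the coefficients of a member, raised to the power $[K_v:\Rr]/[K:\Qq]$. Put $h^+(f)=\sum_v\log\max(1,\|f\|_v)$. These norms are submultiplicative, and $\|f\circ f'\|_v\leq\|f\|_v\max(1,\|f'\|_v)^{\deg f}$.

Quasi-projective varieties carry the height of a fixed projective immersion. A morphism $\varphi$ satisfies $h(\varphi(t))\ll 1+h(t)$. If its fibres are finite, then also $h(t)\ll1+h(\varphi(t))$.
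\end{prg}

\begin{prg}
Let $X\subseteq\Pp^N$ be a variety of dimension $n$ over any field. Denote the coordinates by $l_0,\dots,l_N$; they may be linearly dependent on $X$. Let $R(X)=\bigoplus_dR_d(X)$ be the homogeneous coordinate ring. For $r\in\Rr^{N+1}$ the monomial $l^\alpha$ has weight $\langle r,\alpha\rangle$. Let $w_r(d)$ be the largest total weight of a basis of $R_d(X)$ made of monomials. The expected value is
$$
E(r;X)=\lim_{d\to\infty}\frac{w_r(d)}{d\,\dim R_d(X)}=\frac{e_r(X)}{(n+1)\deg X},
$$
where $e_r(X)$ is the degree of contact. We take maximal weights as in \cite{EF}. The minimal weights of \cite{Mu} and \cite{Fe} would give a weaker theorem. The function $E(r;X)$ is monotone and positively homogeneous in $r$. Adding a constant to all weights adds that constant to it.
\end{prg}

\begin{prg}\label{p:theta}
Let $n\geq1$, and let $a:X\to A$ be a morphism to an abelian variety of dimension $g$. For $\xi\in H^0(A_\Cc,\Omega^1)$ put
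\begin{equation}\label{e:q}
q(\xi)=\frac{n}{\deg X}\int_{X(\Cc)}i\,a^*\xi\wedge\overline{a^*\xi}\wedge c_1(\Ob(1))^{n-1}.
\end{equation}
Let $B$ be a symmetric ample line bundle on $A$, and $\beta$ the invariant form representing $c_1(B)$. It defines a norm $|\xi|_B$ such that $\beta=i\sum\xi_j\wedge\overline{\xi_j}$ for an orthonormal basis. We call $\theta>0$ {\it admissible} if $\theta q(\xi)\leq|\xi|_B^2$ for all $\xi$. We write $|y|^2=\hh(y)$ for the N\'eron--Tate height of $B$ on $A(\Qb)\otimes\Rr$, and $\langle\ ,\ \rangle$ for its scalar product. More generally, $\hh_D$ is the quadratic form attached to $D\in NS(A)\otimes\Qq$.

Suppose that $a(X)$ lies in no translate of a proper abelian subvariety. Then $q$ is positive definite. Put $\Theta=i\sum\xi_j\wedge\overline{\xi_j}$, now for a basis orthonormal with respect to $q$. Up to sign, $\Theta\in\bigwedge^2H^1(A,\Rr)$ is the inverse of the rational alternating form
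\begin{equation}\label{e:psi}
(\varphi,\varphi')\mapsto\frac n{\deg X}\int_Xa^*\varphi\wedge a^*\varphi'\wedge c_1(\Ob(1))^{n-1}.
\end{equation}
Hence $\Theta$ is an ample class in $NS(A)\otimes\Qq$, and $\theta$ is admissible if and only if $\theta\beta\leq\Theta$. Choosing for $B$ a multiple of $\Theta$, we can arrange that $\theta|y|^2=\hh_\Theta(y)$.
\end{prg}

\begin{prg}
A {\it family} consists of a quasi-projective variety $S$, a closed subset $\Xc\subseteq\Pp^N\times S$ whose fibres $X_s$ are irreducible of dimension $n\geq1$, an abelian scheme $\Ac\to S$ with a symmetric relatively ample line bundle $B$, and an $S$-morphism $a:\Xc\to\Ac$. The base may be a point.

\begin{thm}\label{th:main}
Fix a family, a number $\theta$ admissible for all its fibres, and $\delta>0$. There is a constant $c$ with the following property. Let $s\in S(\Qb)$, let $\Sigma$ be a finite set of places of a number field $K$, let $r_v\in\Rr_{\geq0}^{N+1}$ for $v\in\Sigma$, and let $\Gamma\subset A_s(\Qb)$ be a subgroup of finite rank $\rho$. Then the points $x\in X_s(\Qb)$ with $h(x)\geq c(1+h(s))$,
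\begin{equation}\label{e:sys}
\log\frac{|l_j(x)|_w}{|x|_w}\leq-\nu_w\,r_{v,j}\,h(x),\qquad v\in\Sigma,\ w|v,\ j=0,\dots,N,
\end{equation}
and
\begin{equation}\label{e:crit}
\sum_{v\in\Sigma}E(r_v;X_s)+\frac{\theta\,|\pr a(x)|^2}{h(x)}\geq1+\delta
\end{equation}
lie on at most $c^{1+\rho}$ hypersurfaces of degree at most $c$, none of which contains $X_s$.
\end{thm}

Here $w$ runs over the places of $K(x)$. The proof occupies \S2.

\begin{remark}
For $A=0$ this is the criterion of Faltings and W\"ustholz. For $X=A$ and $x\in\Gamma$ the second term of \eqref{e:crit} tends to $1$, so any positive sum of expected values suffices. For a curve of genus $g$, its Jacobian and $a(x)\in\Gamma$, the second term tends to $g$, so for $g\geq2$ no inequalities are needed. Different linear forms at different places are covered by taking all of them as coordinates. We do not make $c$ explicit, and the hypersurfaces are not determined effectively.
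\end{remark}
\end{prg}

\begin{prg}
Suppose that $X$ and $a$ are defined over $K$, and that no $l_j$ vanishes identically on $X$. Put $\lambda_v(x)=(\log(|x|_v/|l_j(x)|_v))_{j}$.

\begin{cor}\label{co:rat}
Suppose that $\Theta$ is defined, and let $\varepsilon>0$. All $x\in X(K)$ outside a proper closed subset satisfy
$$
\sum_{v\in\Sigma}E(\lambda_v(x);X)+\hh_\Theta(a(x))\leq(1+\varepsilon)h(x).
$$
\end{cor}
\begin{proof}
The entries of $\lambda_v(x)/h(x)$ lie in $[0,1]$. Rounding them down to a fine grid leaves finitely many systems \eqref{e:sys}. Apply Theorem \ref{th:main} with $\Gamma=A(K)$, and Northcott's theorem.
\end{proof}
\end{prg}

\begin{prg}\label{p:tools}
The proof of Theorem \ref{th:main} uses three known results.

{\it Siegel's lemma} (\cite{BG}, \S2.9). Consider a homogeneous linear system over $K'$ in $p$ unknowns, whose list of coefficients has $h^+\leq\Delta$. If the solution space has dimension at least $p/C$, there is a non-zero solution of height at most $C(\Delta+\log p)+c(K')$.

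{\it The Product Theorem} (\cite{Fa1}, \S3, in the form of the Corollary in \cite{Ev}). For $m\geq2$, $e\geq1$ and $\varepsilon>0$ there is an integer $C_0$ with the following property. Let $P\neq0$ be a form on $(\Pp^e)^m$ of multidegree $(\delta_1,\dots,\delta_m)$, with $\delta_i\geq C_0\delta_{i+1}$. Its {\it index} at $(z_1,\dots,z_m)$ is the least value of $\sum|\tau_i|/\delta_i$ over the multi-indices $\tau=(\tau_1,\dots,\tau_m)$ of non-zero Taylor coefficients. If the index is at least $\varepsilon$, then some $z_i$ is a zero of a form $f\neq0$ of degree $C_0$ with
$$
\delta_ih(f)\leq C_0(\delta_1+\dots+\delta_m+h(P)).
$$
(The references give a proper subvariety through $z_i$ with such bounds. One obtains $f$ by specializing its Chow form and multiplying by a monomial.)

{\it The Morse inequality} \cite{De1}. Let $\mathcal M$ be a hermitian line bundle with Chern form $\Omega$ on a compact complex manifold of dimension $\nu$. Then $\liminf_k\nu!\,k^{-\nu}h^0(\mathcal M^k)$ is at least the integral of $\Omega^\nu$ over the set where $\Omega$ has at most one negative eigenvalue.
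\end{prg}

\section{Products}

\begin{prg}
We first construct sections over $\Cc$. Let $X$, $a$, $B$ and an admissible $\theta$ be as in \prgref{p:theta}. Suppose that $A\subseteq\Pp^M$, with coordinates $y_0,\dots,y_M$ and $B=\Ob(1)$. For positive integers $b_1,\dots,b_m$ put
$$
\sigma:X^m\to A,\qquad\sigma(x_1,\dots,x_m)=\sum_ib_ia(x_i).
$$

\begin{lem}\label{le:sec}
Let $\Rc\subset[0,1]^{N+1}$ be finite, let $0<\eta<1$, and let $u,u'$ be positive integers with $u'/u<\theta$. There is an integer $m\geq1/\eta$ with the following property. For all $b_1,\dots,b_m$ and all large $k$ there is a non-zero tuple $F=(F_0,\dots,F_M)$ in $\bigotimes_iR_{d_i}(X)$, where $d_i=mukb_i^2$, such that:
\begin{enumerate}
\item[(a)] $F_j\cdot\sigma^*y_{j'}^{u'k}=F_{j'}\cdot\sigma^*y_j^{u'k}$ for all $j,j'$;
\item[(b)] for every $r\in\Rc$, each $F_j$ is a linear combination of products $l^{\alpha_1}\otimes\dots\otimes l^{\alpha_m}$ with
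$$
\sum_i\frac{\langle r,\alpha_i\rangle}{b_i^2}\geq m^2uk\,(E(r;X)-\eta).
$$
\end{enumerate}
\end{lem}

\begin{proof}
We work on a resolution $\widetilde X$ of $X$. The Fubini--Study form $\omega$ is positive almost everywhere, and $\omega^n/\deg X$ is a probability measure. Let $Q(x)\geq0$ be the matrix of the hermitian form
$$
\xi\mapsto|a^*\xi|_\omega^2(x)=\frac{n\,i\,a^*\xi\wedge\overline{a^*\xi}\wedge\omega^{n-1}}{\omega^n}
$$
in a basis $(\xi_j)$ orthonormal for $B$. Then $Q$ is integrable, and its expected value is the matrix of $q$.

On $\widetilde X^m$ consider $\mathcal M=\boxtimes_i\Ob(mub_i^2)\otimes\sigma^*B^{-u'}$. Its Chern form is $\Omega=\Omega_0-u'\sigma^*\beta$, where $\Omega_0=\sum_imub_i^2\omega_i$. The non-zero eigenvalues of $u'\sigma^*\beta$ with respect to $\Omega_0$ are those of the Gram matrix of the forms $\sqrt{u'}\,\sigma^*\xi_j$. This matrix is
$$
Q_m=\frac{u'}u\cdot\frac1m\sum_{i=1}^mQ(x_i),
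$$
and does not involve the $b_i$. In particular $\Omega^{mn}=\det(1-Q_m)\,\Omega_0^{mn}$.

For a matrix $Q'\geq0$ put $\phi(Q')=\det(1-Q')$ if at most one eigenvalue of $Q'$ exceeds $1$, and $\phi(Q')=0$ otherwise. Then $\phi$ is continuous and $|\phi(Q')|\leq1+\operatorname{tr}Q'$. By the law of large numbers $Q_m$ tends to $(u'/u)q$ in $L^1$. So the expected value of $\phi(Q_m)$ tends to $\phi_0=\det(1-(u'/u)q)$, which is positive because $\theta$ is admissible. Put $\Pi=\prod_i\dim R_{d_i}(X)$, so that $\Pi\sim k^{mn}\int\Omega_0^{mn}/(mn)!$. The Morse inequality gives $h^0(\mathcal M^k)\geq\phi_0\Pi/2$, provided that $m$ is large, independently of the $b_i$, and then $k$ is large.

For $r\in\Rc$ take monomial bases of maximal weight of the $R_{d_i}(X)$, and pick an element of each at random. The numbers $\langle r,\alpha_i\rangle/d_i$ are independent and lie in $[0,1]$. Their expected values tend to $E(r;X)$ as $k\to\infty$. By Chebyshev's inequality, for large $k$ at most $\Pi/(m\eta^2)$ products violate the inequality in (b). Moreover $\bigotimes R_{d_i}(X)$ has codimension $o(\Pi)$ in $H^0(\widetilde X^m,\boxtimes\Ob(d_i))$.

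For a section $\psi$ of $\mathcal M^k$ put $F_j=\psi\cdot\sigma^*y_j^{u'k}$. Then (a) holds, and $F\neq0$ if $\psi\neq0$. To have $F_j\in\bigotimes R_{d_i}(X)$ and (b) imposes at most $(M+1)(\#\Rc/(m\eta^2)+o(1))\Pi$ linear conditions on $\psi$. For large $m$ this is less than $\phi_0\Pi/2$.
\end{proof}
\end{prg}

\begin{prg}\label{p:ind}
We begin the proof of Theorem \ref{th:main}. A point satisfying \eqref{e:sys} and \eqref{e:crit} is called a {\it solution}. We prove the following assertion for all families. The theorem is the case $T=S$, $\Yc=\Xc$.

\smallskip
$(*)$ {\it Let $T\to S$ be a morphism of quasi-projective varieties, and $\Yc\subseteq\Xc\times_ST$ a closed subset whose fibres $Y_t$ have dimension at most $e$. For a suitable $c$, the conclusion of Theorem \ref{th:main} holds for those solutions $x\in X_s(\Qb)$ for which there is a $t\in T(\Qb)$ above $s$ with $x\in Y_t$ and $h(x)\geq c(1+h(t))$.}
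\smallskip

We use induction on $e$, and for fixed $e$ on $\dim T$. If $e=0$, then $h(x)\ll1+h(t)$, and for large $c$ there are no such solutions. By the induction and \prgref{p:heights}, we may replace $T$ by a dense open subset or a finite covering, and $\Yc$ by each of its components. We may also replace $S$ by a dense open subset of the closure of the image of $T$. Passing to dense open subsets is called {\it shrinking}, and will be done finitely often.

So we assume that $S$ and $T$ are affine, that $T\to S$ is dominant, that $\Xc\to S$ is flat with integral fibres, and that every $Y_t$ is a variety of dimension $e\geq1$. If $\Yc$ does not dominate $\Xc$, then after shrinking a single form with coefficients in $\Ob(S)$ vanishes on all $Y_t$ and on no $X_s$, and we are done. Otherwise, by generic flatness, we may assume that there is an open set $\Yc^\circ\subseteq\Yc$ which is flat over $\Xc$ and maps onto $T$.

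We omit the coordinates that vanish on $\Xc$, and assume that the others vanish identically on no $X_s$. After shrinking, $\Xc\to S$ has a simultaneous resolution. The eigenvalues of $q$ with respect to $B$ are then constant on $S(\Cc)$, since they are determined by cup products. Hence $\theta$ is admissible for the generic fibre, viewed as a complex variety.

Replace $B$ by a power and rescale $\theta$. After shrinking, $\Ac\subseteq\Pp^M\times S$ with $B=\Ob(1)$, and duplication is given by quartic forms over $\Ob(S)$ without common zero on $\Ac$. A morphism between our projective $S$-schemes is described by finitely many systems of forms over $\Ob(S)$. At each point, every system either vanishes or gives coordinates of the image, and not all of them vanish. Fix such systems for $a$. Tate's limit argument gives
\begin{equation}\label{e:tate}
|y|^2\leq h(y)+C(1+h(s))\quad(y\in A_s(\Qb)),\qquad|a(x)|^2\leq\kappa\,h(x).
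\end{equation}
The second inequality holds for the points in $(*)$ if $c$ is large, and $\kappa$ depends only on the degrees of these systems.

Choose $\eta>0$ small in terms of $\delta$, $N$, $\theta$, $\kappa$. Put $\Rc=(\eta\Zz\cap[0,1])^{N+1}$, and choose $u,u'$ with $\theta-\eta<u'/u<\theta$. Let $m$ be given by Lemma \ref{le:sec} for the generic fibre. Fix $b_0$ with $(1+1/b_0)^2\leq1+\eta$. We only use multipliers of the form
$$
b_i=b_i'\,2^{j_i},\qquad b_0\leq b_i'<2b_0,\quad j_i\geq0.
$$
From now on, constants written $C$ or implied by $\ll$ may depend on all the choices made so far. They never depend on $c$, $s$, $K$, $\Sigma$, $r_v$, $\Gamma$, the points, the $b_i$ or $k$. Constants in $O(\eta)$ depend only on $N$, $\theta$, $\kappa$.

Fix systems of forms for the finitely many morphisms $(y^{(i)})\mapsto\sum b_i'y^{(i)}$. Compose them with iterates of duplication and with the systems for $a$. We obtain a bounded number of systems $G=(G_0,\dots,G_M)$ describing $\sigma$. They have degree $\ll b_i^2$ in the $i$-th block, and over $s$ they satisfy $h^+(G)\ll(1+h(s))\sum b_i^2$. Condition (a) is equivalent to the relations
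\begin{equation}\label{e:rel}
F_jG_{j'}^{u'k}=F_{j'}G_j^{u'k}\qquad\text{for all }G,\ j,\ j'.
\end{equation}
\end{prg}

\begin{prg}\label{p:nf}
For $r\in\Rc$, order the monomials of each degree so that those of smaller weight are larger, breaking ties lexicographically. Take the reduced Gr\"obner basis of the ideal of the generic fibre of $\Yc\to T$. After shrinking, its coefficients lie in $\Ob(T)$, and it specializes to a Gr\"obner basis of the ideal of every $Y_t$. The standard monomials form the {\it $r$-basis} of $R(Y_t)$, which is the same for all $t$. Every monomial is an $\Ob(T)$-linear combination of standard monomials of no smaller weight. So the $r$-basis has maximal weight. The same construction for $\Xc\to S$ shows that, after shrinking, $E(r)=E(r;X_s)$ is independent of $s$ and equals its generic value, for $r\in\Rc$.

The expansions in the $r$-basis of all monomials of degree $d\geq1$ form a list with
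\begin{equation}\label{e:nf}
h^+\ll d\,(1+h(t)).
\end{equation}
Indeed, there is an integral weight vector for which each member of the Gr\"obner basis has its leading monomial strictly heavier than its other monomials. Reducing all non-standard monomials at once lowers their largest weight by at least $1$. So the reduction ends after $O(d)$ rounds. Each round multiplies $\|\cdot\|_w$ by at most the norm of the Gr\"obner basis.

Let $t_1,\dots,t_m\in T(\Qb)$ lie above the same point $s$. The ring $R=\bigotimes_iR(Y_{t_i})$ is a domain. Put
$$
d_i'=(mu+1)kb_i^2,\qquad\Delta=k\sum_ib_i^2(1+h(t_i)).
$$

\begin{lem}\label{le:small}
For all large $k$ there is a non-zero tuple $F$ in $R$, of multidegree $(d_i')$, which satisfies \eqref{e:rel} and {\rm(b)}, and whose expansions in the $r$-bases have $h^+\ll\Delta$. In {\rm(b)} the expected values are the $E(r)$, that is, those of $X_s$.
\end{lem}

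\begin{proof}
Write $T^{(m)}$ for the $m$-fold fibre product over $S$, and similarly for other $S$-schemes. Condition (b) says that certain coefficients in the $r$-bases vanish. So in multidegree $(d_i)$ the conditions \eqref{e:rel} and (b) form a linear system whose coefficients are regular functions on $T^{(m)}$. The set $Z\subseteq T^{(m)}$ where it has a non-zero solution is closed.

Lemma \ref{le:sec} gives a solution $F^0$ on the generic fibre of $\Xc^{(m)}\to S$. The conditions are linear, so we may take it with coefficients in $\Ob(S)$. It is non-zero on a dense open subset of the integral scheme $\Xc^{(m)}$. The morphism $(\Yc^\circ)^{(m)}\to\Xc^{(m)}$ is flat, hence open. So $F^0$ is non-zero on a dense subset of $(\Yc^\circ)^{(m)}$, and this scheme maps onto $T^{(m)}$. Restrictions of $F^0$ satisfy \eqref{e:rel} and (b). Therefore $Z$ is dense, and $Z=T^{(m)}$.

Take a non-zero solution at our point $(t_1,\dots,t_m)$, and multiply it by the elements of $\bigotimes R_{kb_i^2}(Y_{t_i})$. Since the weights are non-negative, the products are solutions of multidegree $(d_i')$. For large $k$ they span a space whose dimension is at least $1/C$ times the number $p$ of unknowns. By \eqref{e:nf} and the bounds for $G$, the linear system has $h^+\ll\Delta$. Also $\log p\ll\Delta$. Apply Siegel's lemma over a number field $K'$ containing the data. For large $k$ we have $c(K')\leq\Delta$. Scale the solution so that one coefficient is $1$, and use \eqref{e:nf} to pass to the other bases.
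\end{proof}
\end{prg}

\begin{prg}\label{p:class}
The solutions with a vanishing coordinate lie on $N+1$ hyperplanes, and we discard them. If any solution remains, summing \eqref{e:sys} gives $\sum_vr_{v,j}\leq1$ for each $j$. Put $\mu_v=\max_jr_{v,j}$, so that $\sum_v\mu_v\leq N+1$. Choose $r^v\in\Rc$ with $\mu_vr^v_j\leq r_{v,j}\leq\mu_v(r^v_j+\eta)$ for all $j$. Then
\begin{equation}\label{e:round}
\sum_v\mu_v(E(r^v)-\eta)\geq\sum_vE(r_v;X_s)-O(\eta).
\end{equation}

By \eqref{e:tate}, the vectors $\pi(x)=\pr a(x)/\sqrt{h(x)}$ lie in a ball of radius $\sqrt\kappa$ in a space of dimension $\rho$. Divide the solutions into at most $C^\rho$ {\it classes}, so that in each class these vectors differ by at most $\eta$.

Let $x_1,\dots,x_m$ belong to one class, and suppose that
\begin{equation}\label{e:H}
H\leq b_i^2h(x_i)\leq(1+\eta)H,\qquad i=1,\dots,m.
\end{equation}
Let $K'\supseteq K$ be a number field containing all the data, and put
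$$
\Phi_w=\exp\big(-\nu_w\mu_vm^2ukH(E(r^v)-\eta)\big)\prod_i|x_i|_w^{d_i'}\qquad(w|v,\ v\in\Sigma).
$$
At the other places $w$ of $K'$ define $\Phi_w$ without the first factor. At those places, $\Phi_w$ bounds the value at $(x_i)$ of every monomial of multidegree $(d_i')$. At $w|v\in\Sigma$ it bounds the value of every such monomial that satisfies the inequality in (b) for $r^v$. This follows from \eqref{e:sys} and \eqref{e:H}.

\begin{lem}\label{le:liou}
Let $c$ be large, and let $z\neq0$ be a vector over $K'$ proportional to the vector with entries $y_j(\sigma(x_1,\dots,x_m))^{u'k}$. If $|z|_w\leq\Lambda_w\Phi_w$ for all $w$, then
$$
\sum_w\log\Lambda_w\geq\tfrac12\,\delta\,m^2ukH.
$$
\end{lem}

\begin{proof}
Write $\sigma$ for $\sigma(x_1,\dots,x_m)$. By \eqref{e:H}, the vector $\pr\sigma/(m\sqrt H)$ is within $O(\eta)$ of $\pi(x_1)$. Projection does not increase norms, and $1+h(s)\ll H/c$. Hence \eqref{e:tate} gives
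$$
h(z)=u'k\,h(\sigma)\geq u'km^2H\,\big(|\pi(x_1)|^2-O(\eta)\big).
$$
On the other hand, since $m\geq1/\eta$, we get from \eqref{e:round} and \eqref{e:H}
$$
\sum_w\log\Phi_w\leq m^2ukH\Big(1-\sum_vE(r_v;X_s)+O(\eta)\Big).
$$
Subtract, and use \eqref{e:crit} for $x_1$. We obtain $\sum\log\Lambda_w\geq m^2ukH(\delta-O(\eta))$.
\end{proof}
\end{prg}

\begin{prg}\label{p:gap}
We claim that the solutions of one class with heights in an interval $[h_0,(1+\eta)h_0]$ lie on one hypersurface of bounded degree not containing $X_s$. This is a form of Mumford's gap principle.

Take all $b_i=b_0$, fix one large $k$, and let $F$ be the product of the generic tuple $F^0$ with $\bigotimes l_0^{kb_0^2}$. It has coefficients in $\Ob(S)$ and degree $d'=(mu+1)kb_0^2$ in each block. After shrinking, it is non-zero on every $X_s^m$. Let $\Xi$ be the set of solutions in question, and $z$ the value of $F$ at a point of $\Xi^m$. By (b) we have $|z|_w\leq\Lambda_w\Phi_w$, where $H=b_0^2h_0$ and
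$$
\sum_w\log\Lambda_w\ll1+h(s)\ll H/c.
$$
For large $c$, condition (a) and Lemma \ref{le:liou} force $z=0$. So $F$ vanishes on $\Xi^m$. If the evaluation map $R_{d'}(X_s)\to\Qb^{\,\Xi}$ were injective, its $m$-th tensor power would be injective too. It is therefore not injective, and the claim follows.
\end{prg}

\begin{prg}\label{p:taylor}
We now prepare to differentiate. After renumbering, the functions $l_j/l_0$ with $1\leq j\leq e$ form a transcendence basis on the generic fibre of $\Yc\to T$. For $j=1,\dots,N$, let $P_j\in\Ob(T)[Z_1,\dots,Z_e,U]$ be a minimal equation for $l_j/l_0$ over this basis. After shrinking, $l_0,\dots,l_e$ are algebraically independent on every $Y_t$, and no $\partial P_j/\partial U$ vanishes identically on any $Y_t$. The zeros of these derivatives lie in a family with fibres of dimension less than $e$. We discard the solutions covered by $(*)$ for that family.

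Let $x\in Y_t$ be a remaining solution with $h(x)\geq c(1+h(t))$, normalized by $l_0(x)=1$. By the implicit function theorem, $Y_t$ is smooth at $x$, with local parameters $Z_j=l_j/l_0-l_j(x)$, $j\leq e$. For any $j$ write $l_j/l_0=l_j(x)(1+\zeta)$. The equation $P_j=0$ becomes
$$
\zeta=\sum c_{\tau,\nu}Z^\tau\zeta^\nu,
$$
where the sum has a bounded number of terms, all with $2|\tau|+\nu\geq2$. The list of the $c_{\tau,\nu}$ has $h^+\ll h(x)$.

By induction, the coefficient of $Z^\tau$ in $\zeta$ is a polynomial in the $c_{\tau',\nu}$ of degree at most $2|\tau|-1$, with non-negative integral coefficients. The sum of these coefficients is at most $C^{|\tau|}$, because the solution converges near $0$ when all $c_{\tau',\nu}$ equal $1$. Hence there are numbers $\varrho_w(x)\geq1$, with $\sum_w\log\varrho_w(x)\ll h(x)$, such that the coefficient of $Z^\tau$ in $l_j/l_0$ has $w$-adic absolute value at most $|l_j(x)|_w\varrho_w(x)^{|\tau|}$.

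Let $x_1,\dots,x_m$ be such points, and consider a monomial of multidegree $(d_i')$. Its Taylor coefficient of order $\tau=(\tau_1,\dots,\tau_m)$ is a sum of at most $2^{\sum(|\tau_i|+ed_i')}$ terms. Each term is bounded at $w$ by the value of the monomial times $\prod_i\varrho_w(x_i)^{|\tau_i|}$. Now let $F$ be given by Lemma \ref{le:small}, expanded in the $r^v$-basis at the places above $v\in\Sigma$. Let $z_\tau$ be the vector of Taylor coefficients of order $\tau$ of $F_0,\dots,F_M$. Under \eqref{e:H} we obtain
\begin{equation}\label{e:der}
|z_\tau|_w\leq\Lambda_w\Phi_w,\qquad\sum_w\log\Lambda_w\ll\Delta+\sum_i|\tau_i|\,h(x_i).
\end{equation}
\end{prg}

\begin{prg}
We finish the proof. Fix an integer $J$ with
\begin{equation}\label{e:J}
(\deg Y_t)^m\big(J^{em}-(J-1)^{em}\big)<J^{em}/2.
\end{equation}
Let $\varepsilon>0$ be a small constant, specified below, and let $C_0$ be the corresponding constant of the Product Theorem. The sets $Y_t\cap\{f=0\}$, where $f\neq0$ is a form of degree $C_0$ in $l_0,\dots,l_e$, make up a family with fibres of dimension less than $e$. Let $c'$ be its constant in $(*)$. We discard the solutions lying on such a set with
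\begin{equation}\label{e:disc}
h(x)\geq c'(1+h(t)+h(f)).
\end{equation}
The constant $c$ is chosen last.

Suppose that one class contains remaining solutions $x_i\in Y_{t_i}$, $i=1,\dots,m$, with $h(x_i)\geq c(1+h(t_i))$ and $h(x_{i+1})\geq2C_0h(x_i)$. For large $H$ we can choose multipliers $b_i$ satisfying \eqref{e:H}. Then
$$
b_i^2\geq C_0b_{i+1}^2,\qquad\Delta\ll kH/c.
$$
Take $k$ large and $F$ as in Lemma \ref{le:small}. Choose $j_0$ with $y_{j_0}(\sigma(x_1,\dots,x_m))\neq0$. By (a), near $(x_1,\dots,x_m)$ we have
\begin{equation}\label{e:loc}
F_j=F_{j_0}\cdot\sigma^*(y_j/y_{j_0})^{u'k}.
\end{equation}
In particular $F_{j_0}\neq0$.

Put $\delta_i=Jd_i'$. Consider the linear equation $P=F_{j_0}F'$ in $R$. The unknowns are a polynomial $P$ of multidegree $(\delta_i)$, involving only $l_0,\dots,l_e$ in each block, and an element $F'\in R$ of multidegree $(\delta_i-d_i')$. We have $\dim R_d(Y_t)\sim(\deg Y_t)\,d^e/e!$. So by \eqref{e:J} the solution space has dimension at least $1/C$ times the number of unknowns. Siegel's lemma and \eqref{e:nf} give a non-zero solution with $h(P)\ll\Delta$. Since $R$ is a domain, $P\neq0$.

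Suppose that $P$ has index at least $\varepsilon$ at the projection of $(x_1,\dots,x_m)$ to $(\Pp^e)^m$. The Product Theorem then gives an $i$ and a form $f$ vanishing at $x_i$, with
$$
h(f)\ll\Delta/\delta_i\ll h(x_i)/c.
$$
For large $c$ this implies \eqref{e:disc}, so $x_i$ was discarded. Hence the index of $P$ is less than $\varepsilon$. The index is additive on products of power series, so the index of $F_{j_0}$, measured with the same $\delta_i$, is also less than $\varepsilon$.

Let $\tau$ realize the index of $F_{j_0}$. By \eqref{e:loc}, $z_\tau$ is non-zero and proportional to the vector in Lemma \ref{le:liou}. Moreover
$$
\sum_i|\tau_i|h(x_i)\leq\varepsilon\max_i\delta_ih(x_i)\ll\varepsilon kH.
$$
Lemma \ref{le:liou} and \eqref{e:der} now give $\delta\ll\varepsilon+1/c$, with a constant independent of $\varepsilon$ and $c$. This is false if $\varepsilon$ was chosen small and $c$ large.

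So no such sequence $x_1,\dots,x_m$ exists. The heights of the remaining solutions of a class are therefore covered by $m-1$ intervals of the form $[h_0,4C_0h_0]$. By \prgref{p:gap}, these solutions lie on a bounded number of hypersurfaces of bounded degree. There are at most $C^\rho$ classes, and the discarded solutions are counted by the induction hypothesis. This proves $(*)$ and Theorem \ref{th:main}.\qed
\end{prg}

\section{Abelian Varieties}

\begin{prg}
Let $A$ be an abelian variety of dimension $g$, with a symmetric ample line bundle $B$. For a subvariety $Y\subseteq A$ of dimension $e\geq1$, let $\alpha_Y$ be the average of the orthogonal projections of $\operatorname{Lie}A_\Cc$ onto the tangent spaces of $Y$, with respect to the measure $\beta^e/\deg Y$. For a point put $\alpha_Y=0$. Then $\alpha_Y$ is self-adjoint, $0\leq\alpha_Y\leq1$, and $\operatorname{tr}\alpha_Y=e$.

For $Y$ polarized by $B$, the form \eqref{e:q} is $q(\xi)=(\alpha_Y^*\xi,\xi)_B$. Thus $\alpha_Y^*$ carries the alternating form \eqref{e:psi} of $A$ to that of $Y$. Both forms are rational, so $\alpha_Y\in\operatorname{End}(A)\otimes\Qq$. Up to a scalar it is the classical endomorphism of Morikawa and Matsusaka. It acts on $A(\Qb)\otimes\Rr$ as a self-adjoint operator with spectrum in $[0,1]$. The quadratic form attached to the class $\beta(\alpha_Y\cdot,\cdot)$ is $\langle\alpha_Y\gamma,\gamma\rangle$.

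\begin{thm}\label{th:dist}
Let $X\subseteq A$ be a subvariety, and $\Gamma\subset A(\Qb)$ a subgroup of finite rank. For $\gamma\in\Gamma$ with $|\gamma|\to\infty$,
$$
\inf_{x\in X(\Qb)}|x-\gamma|^2=|\gamma|^2-\sup_{Y\subseteq X}\langle\alpha_Y\gamma,\gamma\rangle+o(|\gamma|^2),
$$
where $Y$ runs over the subvarieties of $X$.
\end{thm}

\begin{proof}
We may suppose that $B$ is very ample, so that $h(x)=|x|^2+O(1)$, and that $\Gamma$ is stable under $\operatorname{End}(A)$. The orthogonal complement of $\Gamma$ is then stable too, so $\pr$ does not depend on the polarization. Let $0<\delta<1$ be rational.

For the lower bound, let $Y\subseteq X$ have positive dimension, and put $\alpha=\alpha_Y+\delta$. The rational polarization $\beta(\alpha^{-1}\cdot,\cdot)$ has dual norm $(\alpha^*\xi,\xi)_B\geq q(\xi)$. Apply Theorem \ref{th:main} to a multiple of it, with $\Sigma=\emptyset$. All $x\in Y(\Qb)$ of large height outside a proper closed subset satisfy
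\begin{equation}\label{e:cone}
\langle\alpha^{-1}\pr x,\pr x\rangle\leq(1+\delta)|x|^2.
\end{equation}
By the Cauchy--Schwarz inequality, $\langle x,\gamma\rangle^2=\langle\pr x,\gamma\rangle^2\leq(1+\delta)|x|^2\langle\alpha\gamma,\gamma\rangle$. Hence
$$
|x-\gamma|^2\geq|\gamma|^2-(1+\delta)\langle\alpha\gamma,\gamma\rangle\geq|\gamma|^2-\langle\alpha_Y\gamma,\gamma\rangle-3\delta|\gamma|^2.
$$
Points of bounded height satisfy the same final inequality once $|\gamma|$ is large. Start with $Y=X$ and continue with the components of the exceptional set. The process ends after finitely many steps, and gives the lower bound.

For the upper bound fix $Y\subseteq X$ of dimension $e\geq1$; the case of a point is clear. The Chow form of $Y-\gamma$ defines a morphism from $A$ to a projective space. The pull-back of the hyperplane class is the integral over $Y$ of $(\psi^*\beta)^{e+1}$, where $\psi(y,\gamma)=y-\gamma$. Take orthonormal coordinates whose first $e$ axes span $T_yY$. Then
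$$
\psi^*\beta=i\sum_{j\leq e}d(y_j-\gamma_j)\wedge d\overline{(y_j-\gamma_j)}+i\sum_{j>e}d\gamma_j\wedge d\overline{\gamma_j}.
$$
The part of its $(e+1)$-st power of top degree along $Y$ is $(e+1)\beta^e\wedge i\sum_{j>e}d\gamma_j\wedge d\overline{\gamma_j}$. So the class in question is $(e+1)\deg Y\cdot\beta((1-\alpha_Y)\cdot,\cdot)$, and the Chow form has height
$$
(e+1)\deg Y\,\big(|\gamma|^2-\langle\alpha_Y\gamma,\gamma\rangle\big)+O(1+|\gamma|).
$$
By Zhang's inequality (\cite{Zh}, Theorem 5.2), the infimum of the height on a projective variety $Z$ of dimension $e$ is at most the height of its Chow form divided by $(e+1)\deg Z$, plus a constant depending only on the ambient space. Therefore
$$
\inf_{x\in Y(\Qb)}|x-\gamma|^2\leq|\gamma|^2-\langle\alpha_Y\gamma,\gamma\rangle+O_Y(1+|\gamma|).
$$
The $\alpha_Y$ form a bounded subset of a finite-dimensional space. So finitely many $Y$ suffice to approximate the supremum within $\delta|\gamma|^2$ for all $\gamma$.
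\end{proof}
\end{prg}

\begin{prg}
The supremum is explicit in two basic cases.

\begin{cor}
Let $X\subseteq A$ have dimension $n\geq1$. Suppose that $A$ has Picard number one, or that $X$ is a curve in its Jacobian with the theta polarization. Let $\Gamma$ have finite positive rank. Then
$$
\inf_{x\in X(\Qb)}|x-\gamma|^2=\Big(1-\frac ng+o(1)\Big)|\gamma|^2\qquad(\gamma\in\Gamma,\ |\gamma|\to\infty).
$$
The set of $x\in X(\Qb)$ with $|\pr x|^2\geq\vartheta|x|^2$ has bounded height if $\vartheta>n/g$, and unbounded height if $\vartheta<n/g$.
\end{cor}

\begin{proof}
For Picard number one, every symmetric endomorphism is a scalar, so $\alpha_Y=\dim Y/g$. For a curve in its Jacobian, the Riemann relations give $\alpha_X=1/g$. This proves the formula. Enlarging $\Gamma$ and applying \eqref{e:cone} to a descending chain of subvarieties gives boundedness for $\vartheta>n/g$. Conversely, let $|x-\gamma|^2\leq(1-\vartheta)|\gamma|^2$ with $0<\vartheta<n/g$. Then $|x|\gg|\gamma|$, and the squared cosine of the angle between $x$ and $\gamma$ is at least $\vartheta$.
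\end{proof}

\begin{remark}
So on a curve of genus $g$ the critical angle between large algebraic points and $\Gamma$ is $\arccos(1/\sqrt g)$. In a family of curves, Theorem \ref{th:main} bounds by $c^{1+\rho}$ the number of algebraic points of height at least $c(1+h(s))$ inside any fixed smaller angle. The corollary also shows that $\Theta$ cannot be replaced by a larger multiple in Theorem \ref{th:main}.
\end{remark}
\end{prg}

\section{Fibrations}

\begin{prg}
Let $X\subseteq\Pp^N$ and $a:X\to A$ be defined over $K$, with $a$ surjective and $g\geq1$. Suppose that no $l_j$ vanishes identically on $X$, and that $A\subseteq\Pp^M$ is linearly non-degenerate, with $B=\Ob(1)$. Let $X_\Ff$ be the generic fibre over $\Ff=K(A)$, of dimension $e$ and degree $D$. Put $L=c_1(\Ob_X(1))$ and
$$
\Lambda=\frac{a_*(L^{e+1})}{(e+1)D}\in NS(A)\otimes\Qq.
$$
The next theorem says that the degree of contact may be computed on the generic fibre.

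\begin{thm}\label{th:fib}
Let $\varepsilon>0$. All $x\in X(K)$ outside a proper closed subset satisfy
$$
\sum_{v\in\Sigma}E(\lambda_v(x);X_\Ff)+\hh_\Lambda(a(x))\leq(1+\varepsilon)h(x).
$$
\end{thm}

\begin{proof}
Embed $X$ by the products $l_j\,a^*y^\alpha$ with $|\alpha|=k$, and call the image $X_k$. Its hyperplane class is $L+kB$, and its height is $h(x)+k\hh(a(x))+O_k(1)$. For $p=g-1$ and $p=g$, the binomial formula gives
\begin{equation}\label{e:push}
a_*\frac{(L+kB)^{e+p}}{(e+p)!}=\frac D{e!}\Big(\frac{(\Lambda+kB)^p}{p!}+O(k^{p-2})\Big).
\end{equation}
Insert this in \eqref{e:q}. The polarization attached to $X_k$ satisfies $\Theta_k\geq(1-Ck^{-2})(\Lambda+kB)$.

Give $l_j\,a^*y^\alpha$ the weight $r_j\geq0$. Multiply a monomial basis of $R_d(X_\Ff)$ of maximal weight by a monomial basis of $R_{kd}(A)$. The products are linearly independent in $R_d(X_k)$. By \eqref{e:push}, for large $d$ they fill a proportion at least $1-C/k$ of it. Hence $E(r;X_k)\geq(1-C/k)E(r;X_\Ff)$.

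Apply Corollary \ref{co:rat} to $X_k$, with $k^{-2}$ in place of $\varepsilon$. The terms $k\hh(a(x))$ cancel. We have $\hh(a(x))\ll1+h(x)$ and $\sum_vE(\lambda_v(x);X_\Ff)\leq(N+1)h(x)$. So we obtain the required inequality with error $O(h(x)/k)+O_k(1)$. Take $k$ large and use Northcott's theorem.
\end{proof}

A sequence in a variety is {\it generic} if every proper closed subset contains only finitely many of its terms. Take $X=A$ with a symmetric embedding. Then $E(r;X_\Ff)=\max r_j$ and $\Lambda=L$. Any $f\in\Ff^*$ is a quotient of two coordinates in such an embedding. We recover Faltings' estimate
\begin{equation}\label{e:fal}
\log|f(\gamma)|_v=o(\hh(\gamma))
\end{equation}
along generic sequences in $A(K)$.
\end{prg}

\begin{prg}
In the Subspace Theorem with moving targets \cite{RV1}, the heights of the coefficients must be $o(h(x))$. If the coefficients are parametrized by an abelian variety, no such condition is needed.

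\begin{thm}\label{th:sub}
For $v\in\Sigma$ let $f_{v,0},\dots,f_{v,n}$ be linearly independent linear forms in $n+1$ variables with coefficients in $\Ff=K(A)$, and let $\varepsilon>0$. There are a proper closed subset $Z\subset A$ and finitely many non-zero linear forms $f_1,\dots,f_p$ over $\Ff$ with the following property. If $\gamma\in(A\setminus Z)(K)$ and $x\in\Pp^n(K)$ satisfy
$$
\sum_{v\in\Sigma}\sum_{j=0}^n\log\frac{|f_{v,j}(\gamma;x)|_v}{|x|_v}\leq-(n+1+\varepsilon)h(x)-\varepsilon\hh(\gamma),
$$
then $f_i(\gamma;x)=0$ for some $i$.
\end{thm}

\begin{proof}
Suppose not. Since $\Ff$ is countable, there is a sequence of solutions $(\gamma,x)$ such that the $\gamma$ are generic in $A$, and each non-zero linear form over $\Ff$ vanishes at only finitely many terms. We may assume that the sequence is generic in a subvariety $X\subseteq A\times\Pp^n$. Put $H=h(x)+\hh(\gamma)$, and let $V$ be the space of linear forms over $\Ff$. Passing to a subsequence, we obtain finite limits
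$$
\frac{\gamma}{\sqrt H}\to\xi\in A(K)\otimes\Rr,\qquad\frac{h(x)}H\to\zeta,\qquad\frac1H\log\frac{|x|_v}{|f(\gamma;x)|_v}\to\chi_v(f)\quad(0\neq f\in V).
$$
By \eqref{e:fal}, $\chi_v$ is invariant under $\Ff^*$. So it defines a decreasing filtration of $V$ by $\Ff$-subspaces.

Consider an $\Ff$-vector space which is the generic fibre of a torsion-free sheaf $\Wc$ on $A$, with one filtration for each $v\in\Sigma$. Its {\it degree} is $\hh_{c_1(\Wc)}(\xi)$ plus the sum of the jumps of the filtrations, counted with multiplicity. Its {\it slope} is the degree divided by the dimension. Subspaces carry the saturated subsheaf and the induced filtrations, and quotients carry the quotient structures.

These objects are adelic vector bundles in the sense of \cite{CM}. The places of $\Ff$ are the prime divisors $D'$ of $A$, with weights $\hh_{D'}(\xi)\geq0$, together with $\#\Sigma$ copies of the trivial absolute value. They are all non-archimedean, and the characteristic is zero. So the tensor product theorem of \cite{CM}, Chapter 5, applies: if all non-zero quotients of $W$ have slope at least $\mu$, then all non-zero quotients of $W^{\otimes d}$ have slope at least $d\mu$.

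With the sheaf $\Ob_A^{n+1}$, the space $V$ has slope at least $\mu=\zeta+\varepsilon/(n+1)$. Let $W\subseteq V$ be a non-zero subspace of least dimension with slope at least $\mu$. Then all its non-zero quotients have slope at least $\mu$. Let $\Wc\subseteq\Ob_A^{n+1}$ be its sheaf.

For large $k_0$ choose non-zero sections $l_0,\dots,l_N$ spanning $H^0(\Wc\otimes B^{k_0})$. We may assume that they embed $\Pp(\Wc)$ in $\Pp^N$. After division by $y_0^{k_0}$ they are elements of $W$, and we may assume that they include a basis adapted to each $\chi_v$. Let $X'\subseteq\Pp(\Wc)$ be the closure of the image of $X$, let $\Lambda$ be its class, and put $r_{v,j}=\chi_v(l_j)$. No $l_j$ vanishes identically on $X'$.

The space $R_d(X'_\Ff)$ is a quotient of $W^{\otimes d}$. For large $d$ its sheaf is $a_*\Ob_{X'}(d)\otimes B^{-k_0d}$. The jumps of its $v$-th filtration add up to $w_{r_v}(d)$. By Riemann--Roch, $c_1(a_*\Ob_{X'}(d))$ divided by $d$ times the rank tends to $\Lambda$. Hence
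\begin{equation}\label{e:slope}
\sum_vE(r_v;X'_\Ff)+\hh_\Lambda(\xi)-k_0\hh(\xi)\geq\mu.
\end{equation}

Let $x'=(l_j(\gamma;x))_j$, and let $y$ be the coordinate vector of $\gamma$. The points $x'$ are generic in $X'$. Put $\beta_v=\log(|y|_v^{k_0}|x|_v/|x'|_v)$ for every place $v$. These numbers are bounded below, by $0$ at almost all places. Therefore
$$
h(x')\leq h(x)+k_0\hh(\gamma)-\sum_{v\in\Sigma}\beta_v+O(1).
$$
By \eqref{e:fal}, the $j$-th entry of $\lambda_v(x')$ is $r_{v,j}H-\beta_v+o(H)$. Apply Theorem \ref{th:fib} to $x'$. The $\beta_v$ cancel, and we find that the left side of \eqref{e:slope} is at most $\zeta$. This is a contradiction.
\end{proof}

\begin{remark}
Let $A$ be an elliptic curve over $\Qq$, and let $f\in\Qq(A)$ be non-constant. Then the partial quotients of $f(\gamma)$, for $\gamma\in A(\Qq)$, are at most $\exp(o(\hh(\gamma)))$. In particular the length of the continued fraction tends to infinity. Indeed, apply the theorem to $x_0$ and $x_1-fx_0$ at the real place. A convergent followed by a partial quotient larger than $\exp(\delta\hh(\gamma))$ must be $f'(\gamma)$, for one of finitely many functions $f'\neq f$. This contradicts \eqref{e:fal} for $f-f'$. For quotients of power sums compare \cite{CZ}.
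\end{remark}
\end{prg}

\section{Integral Points}

\begin{prg}
P.~Autissier \cite{Au1} proved that, in dimension $n\geq2$, integral points on the complement of $2n$ properly intersecting ample divisors are not dense. Each holomorphic $1$-form removes one dimension from this count.

\begin{thm}\label{th:int}
Let $X$ be a smooth projective variety over $K$ of dimension $n\geq1$, and put $g=h^0(X,\Omega^1)$. Let $D_1,\dots,D_p$ be ample effective divisors which intersect properly. If $p>2(n-g)$ and $p\geq1$, then no set of $\Sigma$-integral points on $X\setminus\bigcup D_i$ is Zariski dense.
\end{thm}

\begin{proof}
Take a generic sequence of integral points $x$, and let $a:X\to A$ be the Albanese map. By \cite{Fa2}, rational points on a subvariety of $A$ are dense only if it is a coset. So $a$ is surjective. If $g=0$, use the classical Subspace Theorem in place of Theorem \ref{th:sub} below. By \eqref{e:fal}, closed subsets of $X$ that do not dominate $A$ have local heights $o(h(x))$ at each $v\in\Sigma$. This settles the case $e=n-g=0$, so let $e\geq1$.

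Let $L=\sum D_i$, after replacing the $D_i$ by suitable multiples. We can arrange that $L^{e-1}D_i<L^e/(2e)$ on $X_\Ff$ for all $i$. Indeed, maximizing $\prod b_i$ subject to $(\sum b_iD_i)^e=1$ makes the numbers $b_iD_i(\sum b_jD_j)^{e-1}$ equal to $1/p$, as in \cite{Le1}. Siu's inequality $\operatorname{vol}(L-tD_i)\geq L^e-etL^{e-1}D_i$ then gives $\delta>0$ such that, for large $k$,
\begin{equation}\label{e:beta}
\sum_{j\geq1}h^0(X_\Ff,kL-jD_i)\geq(1+\delta)\,k\,h^0(X_\Ff,kL),\qquad i=1,\dots,p.
\end{equation}
Fix such a $k$ for which $V=H^0(X_\Ff,kL)$ is base point free and has a basis of global sections on $X$. This basis maps $x$ to a point $z$ with $h(z)\leq kh_L(x)+O(1)$.

We may assume that the local height of $D_i$ at $v$, divided by $h_L(x)$, tends to a limit $t_{v,i}\geq0$. Integrality gives $\sum_{v,i}t_{v,i}=1$. For fixed $v$, the divisors with $t_{v,i}>0$ have a common point on $X_\Ff$. Filter $V$ by letting the piece of level $\ell$ consist of the sections lying locally in the sum of the ideals $\Ob(-\sum j_iD_i)$ with $\sum t_{v,i}j_i\geq\ell$. Autissier's concavity theorem (\cite{Au2}, Th\'eor\`eme 3.6, applied over the field $H^0(X_\Ff,\Ob)$) says that the sum of the jumps is at least
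$$
\sum_it_{v,i}\sum_{j\geq1}h^0(X_\Ff,kL-jD_i).
$$

Let $(f_{v,j})$ be an adapted basis, regarded as linear forms in $z$ over $\Ff$. A form of level $\ell$ satisfies $\log(|f(a(x);z)|_v/|z|_v)\leq-(\ell-o(1))h_L(x)$, since vertical denominators and base points contribute $o(h_L(x))$. By \eqref{e:beta},
$$
\sum_{v,j}\log\frac{|f_{v,j}(a(x);z)|_v}{|z|_v}\leq-(1+\delta-o(1))\,k\dim V\cdot h_L(x).
$$
Since $\hh(a(x))\ll h_L(x)$, Theorem \ref{th:sub} applies. A non-zero element of $V$ vanishes at infinitely many $x$, which contradicts genericity.
\end{proof}

\begin{remark}
On an irregular surface three divisors suffice. Vojta's theorem on semiabelian varieties \cite{Vo3} requires $p>n-g+\rho'$, where $\rho'$ is the rank of the span of the $D_i$ in $NS(X)$. Theorem \ref{th:int} does not involve this rank.
\end{remark}
\end{prg}

\end{document}
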